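\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\diam}{\mathfrak{d}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}

\title{Ergodicity of infinite volume $\Phi^4_3$\\ up to and at the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
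We determine when the $\Phi^4_3$ dynamic on $\R^3$ is ergodic. For every coupling constant, its invariant measure is unique if and only if the mass is at least the critical value at which the susceptibility diverges. Above this value, solutions with a common noise synchronise exponentially fast, uniformly in their initial data, and correlations decay exponentially. At the critical value they still synchronise, but not exponentially fast. Uniqueness was previously known at small coupling. The proof combines an ultracontractivity bound with the sharpness and continuity of the phase transition, both of which we establish for the continuum theory.
\end{abstract}

\tableofcontents

\section{Introduction}

The $\Phi^4_3$ theory with coupling $\lambda>0$ and mass parameter $r\in\R$ is formally the Gibbs measure of the energy
\[
\int_{\R^3}\Big(\frac12|\nabla\phi|^2+\frac r2\phi^2+\frac\lambda4\phi^4\Big)\,\md x\;.
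\]
To give it a meaning, take $\eps=2^{-n}$ and $\ell\in\N_+$, and equip $\Lambda=(\eps\Z/\ell\Z)^3$ with $\eps^3$ times the counting measure. Including an external field $h$, the lattice approximation is
\begin{equation}\label{e:lattice}
\mu^{r,h}_{\eps,\ell}(\md\phi)\propto\exp\Big(-\int_\Lambda\Big(-\frac12\phi\Delta_\eps\phi+\frac{r+c_{\eps,\ell}}2\phi^2+\frac\lambda4\phi^4-h\phi\Big)\Big)\,\md\phi\;.
\end{equation}
Here $c_{\eps,\ell}=-3\lambda\mathcal G(0)+6\lambda^2\int_\Lambda\mathcal G^3$, and $\mathcal G$ is the kernel of $(1-\Delta_\eps)^{-1}$. The coupling $\lambda>0$ is arbitrary and fixed throughout.

As $\eps\to0$, these measures converge to measures $\mu_\ell^{r,h}$ on distributions over the torus $\T^3_\ell$. Writing $(\cdot,\cdot)$ for the $L^2$ pairing on the torus, define the magnetisation and the susceptibility by
\[
m_\ell(r,h)=\ell^{-3}\mu_\ell^{r,h}\big((\phi,1)\big)\;,\qquad \chi_\ell(r)=\ell^{-3}\mu_\ell^{r,0}\big((\phi,1)^2\big)\;,
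\]
and set
\[
\chi_\infty(r)=\limsup_{\ell\to\infty}\chi_\ell(r)\;,\qquad m_*(r)=\lim_{h\searrow0}\limsup_{\ell\to\infty}m_\ell(r,h)\;.
\]
The critical mass is $r_c=\inf\{r:\chi_\infty(r)<\infty\}$. It is known to be a real number, see \cite{FSS76,CGW22} and \cite[Section~1]{BD24}.

The Langevin dynamic of the theory at $h=0$ is the singular SPDE
\begin{equation}\label{e:spde}
\partial_t\Phi=\Delta\Phi-(r-\infty)\Phi-\lambda\Phi^3+\sqrt2\,\xi\;,
\end{equation}
where $\xi$ is space-time white noise \cite{Hai14}. Duch, Hairer, Yi and Zhao \cite{DHYZ25} constructed its solution $\Phi(\phi;t)$ on $\R^3$ for all initial data $\phi$ in a weighted Besov space $E$. Their main theorem states that, for $r=1$ and sufficiently small $\lambda$, the invariant measure is unique and solutions approach each other exponentially fast.

Our first result removes the smallness assumption and settles the question of uniqueness for all parameters. Set
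\[
\diam(t)=\sup_{\phi,\phi'\in E}\|\Phi(\phi;t)-\Phi(\phi';t)\|_E\;,
\]
where all solutions are driven by the same noise.

\begin{thm}\label{t:main}
Let $\lambda>0$ and $p\in[1,\infty)$.
\begin{enumerate}
\item If $r>r_c$, then \eqref{e:spde} has a unique invariant measure on $E$, and there are $C,c>0$ such that $\EE\,\diam(t)^p\le Ce^{-ct}$ for $t\ge1$.
\item If $r=r_c$, then the invariant measure is unique and $\EE\,\diam(t)^p\to0$ as $t\to\infty$. The convergence is not exponentially fast.
\item If $r<r_c$, then there are invariant measures $\mu^\pm$ with means $\mu^\pm(\phi(f))=\pm m_*(r)\int f$, and
\[
m_*(r)^2\ge\frac{2(r_c-r)}{3\lambda}\;.
\]
\end{enumerate}
\end{thm}

The second result describes the invariant measure whenever it is unique.

\begin{thm}\label{t:os}
For $r\ge r_c$, the invariant measure is $\mu=\lim_{\ell\to\infty}\mu_\ell^{r,0}$. It is Euclidean invariant and reflection positive, and $\phi(f)$ has sub-Gaussian tails for $f\in C_c^\infty(\R^3)$. For $F,G\in C^1_b(\R)$, $f,g\in C_c^\infty(\R^3)$ and $|L|\ge1$,
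\[
\big|\Cov_\mu\big(F(\phi(f)),G(\phi(g(\cdot-L)))\big)\big|\lesssim
\begin{cases}e^{-c|L|}&\text{if }r>r_c\;,\\ |L|^{-1}&\text{if }r=r_c\;,\end{cases}
\]
with $c=c(\lambda,r)>0$. At $r=r_c$ the two-point function is not integrable.
\end{thm}

\begin{rmk}
The proofs rely on the comparison principle and on correlation inequalities for scalar ferromagnets. Unlike the small coupling argument of \cite{DHYZ25}, they do not extend to vector-valued fields. We do not obtain a rate of convergence at $r_c$, nor a classification of the invariant measures for $r<r_c$.
\end{rmk}

\subsection{Short literature review}

At small coupling, the Osterwalder--Schrader axioms and the mass gap for $\Phi^4_3$ go back to \cite{FO76,MS76}. Besides \cite{DHYZ25}, the work closest to ours is that of Bauerschmidt, Dagallier and Weber \cite{BDW25}, who proved uniqueness of the invariant measure of the $\Phi^4_2$ dynamic for $r>r_c$. They combine the log-Sobolev inequality of \cite{BD24} with a propagation speed estimate and a bound on the relative entropy at time one. They leave open both the entropy bound in three dimensions and non-uniqueness for all $r<r_c$. Theorem~\ref{t:ultra} below gives such an entropy bound. It is proportional to the volume, so that monotonicity lets us work per unit volume, in the spirit of \cite{Hol71}, and no propagation speed estimate is needed. Deriving synchronisation from monotonicity follows \cite{GT20} and \cite[Section~2.3]{DHYZ25}. Recent results for variants of the model are in \cite{DFT26,DG26}.

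Our entropy estimate uses stochastic localisation \cite{Eld13,CE22}, which is a form of the Polchinski flow of \cite{BB21}. The idea of controlling this flow by the Ding--Song--Sun inequality \cite{DSS23}, and the ultraviolet estimate needed to do so, are due to Bauerschmidt and Dagallier \cite{BD24}. What we add is a bound on the large scale part of the flow which holds at every temperature.

On the lattice, sharpness of the transition is due to Aizenman, Barsky and Fern\'andez \cite{ABF87}, see also \cite{EHL26,PV26}. We use their differential inequality, after observing that it has a form with cutoff independent constants. Continuity of the transition was proved for the Ising model on $\Z^3$ in \cite{ADS15}, see also \cite{Rao20}, and for lattice $\phi^4$ in \cite{GPPS22}. These proofs rest on uniqueness of an infinite cluster at fixed lattice spacing, and do not give bounds uniform in $\eps$. We use the Lee--Yang theorem instead to exclude a jump of the energy. That continuity of the energy forces even correlations to agree is an idea of Lebowitz \cite{Leb77}, and our cutoff independent version of it uses random current arguments of the kind found in \cite{Aiz82,AG83}. For earlier combinations of analyticity in the field with correlation inequalities, see \cite{MMP84}.

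\subsection{Relation between parameter conventions}

The equation in \cite{DHYZ25} has noise $\xi$ rather than $\sqrt2\,\xi$, which amounts to rescaling $\Phi$ and changing $\lambda$ by a factor $2$. Its solution theory is written for $r=1$. As pointed out after Theorem~1.2 of that paper, it applies to all $r$, since a change of $r$ is a finite shift of a renormalisation constant. The quantities $\mathcal G(0)$ and $\frac23\int\mathcal G^3$ are the lattice versions of the constants $C^{(1)}$ and $C^{(2)}$ used there, so $r$ has the same meaning in both regularisations.

\section{Main technical results}

We first state the known results that we use. We then formulate our estimates, whose proofs occupy Sections~\ref{s:entropy} and~\ref{s:transition}, and deduce Theorems~\ref{t:main} and~\ref{t:os} from them.

Let $\kappa=10^{-4}$, $\av{x}=(1+|x|^2)^{1/2}$ and $w=\av{\cdot}^{-\kappa}$. Set
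\[
E=\mathcal C^{-\frac12-\kappa}(w)\;,\qquad E'=\mathcal C^{-\frac12-\frac\kappa2}(w^{1/2})\;,
\]
where $\mathcal C^\alpha(w)$ is the completion of $C_c^\infty$ for the norm $\sup_j2^{\alpha j}\|w\,\delta_j\phi\|_{L^\infty}$ and $\delta_j$ are the Littlewood--Paley blocks. The embedding $E'\subset E$ is compact. We write $\mu_\ell=\mu^{r,0}_\ell$. Constants may depend on $\lambda$ and $r$, but never on $\eps$ or $\ell$. In the phrase ``for small $\eps$'', the threshold may depend on $\ell$ and on all other parameters.

\begin{thm}[{\cite[Theorem~2.2, Lemma~2.19]{DHYZ25}, \cite[Theorem~1.1]{HM18}, \cite{HS22}}]\label{t:torus}
The renormalised equations on $\T_\ell^3$ with mollified noise converge to a Feller process $\Phi_\ell$ on $\mathcal C^{-1/2-\kappa}(\T^3_\ell)$, with semigroup $P_t^\ell$. Its unique invariant measure is $\mu_\ell=\lim_{\eps\to0}\mu^{r,0}_{\eps,\ell}$, and $\mu_\ell$ has full support. The stationary Langevin dynamic of $\mu^{r,0}_{\eps,\ell}$ converges to the stationary version of $\Phi_\ell$ in finite dimensional distributions.
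\end{thm}

\begin{thm}[{\cite[Theorem~2.5]{DHYZ25}}]\label{t:infinite}
The solution $\Phi$ on $\R^3$ is a Markov process on $E$, with semigroup $P_t$. It is continuous in the initial condition and Euclidean covariant in law. The moments of $R_t=\sup_{\phi\in E}\|\Phi(\phi;t)\|_{E'}$ are bounded uniformly in $t\ge1$. If $\phi_\ell\in\mathcal C^{-1/2-\kappa}(\T^3_\ell)$ converge to $\phi$ in $E$, then $\Phi_\ell(\phi_\ell;t)\to\Phi(\phi;t)$ in $E$ in probability, for each $t>0$.
\end{thm}

On the lattice, $\av{\cdot}$ also denotes expectation under \eqref{e:lattice}, and $\av{\cdot\,;\cdot}$ denotes covariance. We write $m=m_{\eps,\ell}(r,h)$ for the magnetisation, $S=S^r_{\eps,\ell}$ for the two-point function at $h=0$, and $\chi=\chi_{\eps,\ell}(r)=\int_\Lambda S$. We use the following facts, for which we refer to \cite{SG73} and \cite[Chapter~4]{GJ87} unless another source is given. In (C1)--(C3), both $r$ and $h$ may depend on the site.
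\begin{itemize}
\item[(C1)] \emph{Griffiths.} For $h\ge0$, moments of $\phi$ are non-negative, increase with $h$ and decrease with $r$.
\item[(C2)] \emph{GHS and Lebowitz.} Third cumulants are non-positive for $h\ge0$, and fourth cumulants are non-positive for $h=0$. In these respective cases,
\[
\tfrac12\av{\phi_x;\phi_u^2}\le\av{\phi_x;\phi_u}\av{\phi_u}\;,\qquad \tfrac12\av{\phi_x\phi_y;\phi_u^2}\le S(x,u)S(u,y)\;.
\]
\item[(C3)] \emph{FKG and Ding--Song--Sun.} For every $h$, increasing functions are positively correlated. If $a(h)$ is the mean of $\phi$ in the field $h$, then
\[
a(g+k)-a(g-k)\le2a(k)\qquad\text{for all }g\in\R^\Lambda,\ k\in\R_{\ge0}^\Lambda\;.
\]
This is \cite[Theorem~1.1]{DSS23}, transferred to \eqref{e:lattice} by the approximation of \cite{SG73} recalled in Section~\ref{s:sharp}. In particular $0\le\av{\phi_x;\phi_y}\le S(x,y)$ for every $h$.
\item[(C4)] \emph{Lee--Yang.} The partition function is an even entire function of $h$, of order less than $2$, with purely imaginary zeros. By its Hadamard product, $m(r,\cdot)$ is holomorphic with non-negative real part on $\{\operatorname{Re}h>0\}$.
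\item[(C5)] \emph{Infrared bound} \cite{FSS76}. For $p\ne0$, one has $0\le\hat S(p)\le\eps^2/\sum_i(2-2\cos\eps p_i)$.
\item[(C6)] \emph{Ultraviolet bound} \cite[Proposition~4.1]{BD24}. For every $r$ there is $u_0\ge1$ such that
\[
\sup_{\eps,\ell}\int_{u_0}^\infty\big(\chi_{\eps,\ell}(r+u)-u^{-1}\big)_+\,\md u<\infty\;.
\]
\end{itemize}
For constant $r$ and $h>0$, (C1) and (C2) give
\begin{equation}\label{e:diff}
0\le\partial_hm\le\frac mh\le\chi\;,\qquad 0\le-\partial_rm\le m\,\partial_hm\;,\qquad 0\le-\partial_rS\le S*S\;.
\end{equation}
Thus $1/\chi$ is non-decreasing and $1$-Lipschitz in $r$. So is $1/\chi_\infty$, whence
\begin{equation}\label{e:chi}
\chi_\infty(r_c)=\infty\;,\qquad\chi_\infty(r)\ge(r-r_c)^{-1}\quad\text{for }r>r_c\;.
\end{equation}
At $h=0$, (C3) yields
\begin{equation}\label{e:subg}
\log\av{e^{(f,\phi)}}\le\tfrac12(|f|,S*|f|)\le\tfrac12\chi\|f\|_{L^2}^2\;.
\end{equation}
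Since $(\phi,1)$ is tight as $\eps\to0$ and $\av{(\phi,1)^4}\le3\av{(\phi,1)^2}^2$, we have $\sup_\eps\chi_{\eps,\ell}<\infty$ for each $\ell$. Hence polynomial and exponential moments of $\phi(f)$ converge as $\eps\to0$. In particular $\mu_\ell^{r,h}\propto e^{h(\phi,1)}\mu_\ell$, $m_{\eps,\ell}\to m_\ell$ and $\chi_{\eps,\ell}\to\chi_\ell$.

The last input is a consequence of the space-time localisation bound of \cite{MW20}, derived in Appendix~\ref{s:apriori}.

\begin{lem}\label{l:apriori}
For $r\in\R$ and $h\ge0$, one has $\mu_\ell^{r,h}(\|\phi\|_{E'}^2)\le C(1+h)^{3/2}$ and $m_\ell(r,h)\le C(1+h)^{3/4}$.
\end{lem}

\subsection{Finite volume dynamic}

The first estimate holds at all temperatures.

\begin{thm}\label{t:ultra}
For every $r\in\R$ there is $C$ such that $P_1^\ell(\phi,\cdot)\le e^{C\ell^3}\mu_\ell$ for all $\ell$ and all initial conditions $\phi$.
\end{thm}

Together with hypercontractivity, it bounds the dynamical magnetisation by the static one.

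\begin{thm}\label{t:relax}
Let $r\ge r_c$. There is $C$ with the following property. For every $\theta\in[0,1]$ with $r+\theta>r_c$ there is $K<\infty$ such that
\[
\ell^{-3}\,\EE(\Phi_\ell(\phi;t),1)\le m_\ell(r,h)+\frac Ch\big(\theta+e^{-(t-1)/K}\big)
\]
for all $\ell$, $\phi$, $h>0$ and $t\ge1$.
\end{thm}

\subsection{Phase diagram}

The remaining estimates concern the measures alone. On the torus, $|x|$ is the Euclidean distance to the origin.

\begin{thm}\label{t:gap}
For $r>r_c$ there are $C,c>0$ such that $\int_\Lambda e^{c|x|}S^r_{\eps,\ell}(x)\,\md x\le C$ for all $\ell$ and small $\eps$.
\end{thm}

\begin{thm}\label{t:sharp}
For $r<r_c$, one has $m_*(r)^2\ge2(r_c-r)/(3\lambda)$.
\end{thm}

\begin{thm}\label{t:cont}
One has $m_*(r_c)=0$.
\end{thm}

The idea behind Theorem~\ref{t:cont} is to approach $(r_c,0)$ along the rays $(r,h)=(r_c+\tau,z\tau)$. For large $z$, the GHS inequality shows that the magnetisation tends to $m_*(r_c)$. By the Lee--Yang theorem the limit is analytic in $z$, so the same is true for arbitrarily small $z>0$. When $z$ is small, however, switching on the field hardly changes $\av{\phi_0^2}$. We show that it then hardly changes $\av{\phi_0\phi_x}$ either, and the infrared bound forces $m_*(r_c)=0$.

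The proof of Theorem~\ref{t:cont} uses Lemma~\ref{l:twopoint} below for $r>r_c$. That case relies only on the first part of Theorem~\ref{t:main}, whose proof does not use Theorem~\ref{t:cont}.

\subsection{Applications}

We begin with a way of producing invariant measures. From now on, $\nabla$ is the gradient on $L^2(\Lambda)$ and $\|\cdot\|$ is the $L^2$ norm. For $\mu=\mu^{r,0}_{\eps,\ell}$ we write $I(F)=\mu(\|\nabla F\|^2/F)$.

\begin{lem}\label{l:invariant}
Let $\ell_k\to\infty$ and $0\le h_k\to0$. The measures $\mu_{\ell_k}^{r,h_k}$ are tight on $E$, and their limit points are invariant for $P_t$.
\end{lem}

\begin{proof}
Tightness follows from Lemma~\ref{l:apriori}. Let $F$ be a $C^1_b$ function of finitely many variables $\phi(f_i)$ with $f_i\in C_c^\infty$. On the lattice, let $\bar F$ be the integral over $\Lambda$ of the translates of $F$, so that $\|\nabla\bar F\|\le C_F\ell^{3/2}$. Run the lattice dynamic with $h=0$ from $\mu^{r,h}_{\eps,\ell}$, and let $\rho_s$ be its density at time $s$ with respect to $\mu=\mu^{r,0}_{\eps,\ell}$. Entropy dissipation gives $\int_0^\infty I(\rho_s)\,\md s\le\Ent_\mu\rho_0\le\ell^3hm$. Therefore
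\[
|\mu(\bar F\rho_t)-\mu(\bar F\rho_0)|\le\int_0^t|\mu((\nabla\bar F,\nabla\rho_s))|\,\md s\le C_F\ell^{3/2}\int_0^t\sqrt{I(\rho_s)}\,\md s\le C_F\ell^3\sqrt{thm}\;.
\]
By translation invariance, Theorem~\ref{t:torus} and \eqref{e:subg}, it follows that
\[
|\mu_\ell^{r,h}(P^\ell_tF)-\mu_\ell^{r,h}(F)|\le C_F\sqrt{th\,m_\ell(r,h)}\;.
\]
Along a subsequence converging to $\nu$, Skorokhod's representation and Theorem~\ref{t:infinite} then give $\nu(P_tF)=\nu(F)$.
\end{proof}

Next, we reduce synchronisation to the decay of
\[
M(t)=\sup_{n\in\N}\liminf_{\ell\to\infty}\ell^{-3}\,\EE(\Phi_\ell(n;t),1)\;,
\]
where $n$ is viewed as a constant initial condition.

\begin{lem}\label{l:sync}
For $p\ge1$ there are $C,\beta>0$ such that $\EE\,\diam(t)^p\le CM(t)^\beta$ for $t\ge1$. If $M(t)\to0$, then there is exactly one invariant measure.
\end{lem}

\begin{proof}
The comparison principle holds for the equations with mollified noise, and passes to the limit for initial data that are constant or in $C_c^\infty$. Hence the distributions $N_n=\Phi(n;t)-\Phi(-n;t)$ form an increasing sequence of non-negative measures. For $0\le f\in C_c^\infty$, Fatou's lemma and the translation and sign symmetries of $\Phi_\ell$ give $\EE N_n(f)\le2M(t)\int f$. By monotone convergence, $Z=\sup_n\int\av{x}^{-4}N_n(\md x)$ satisfies $\EE Z\lesssim M(t)$.

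Let $\phi,\phi'$ belong to a countable subset of $C_c^\infty$ that is dense in $E$, and put $v=\Phi(\phi;t)-\Phi(\phi';t)$. Then $-N_n\le v\le N_n$ for large $n$. The kernel of $\delta_j$ is bounded by $C2^{3j}\av{x}^{-4}$, so
\[
|\delta_jv(x)|\lesssim\min\big\{2^{3j}\av{x}^4Z,\ 2^{j(1+\kappa)/2}\av{x}^{\kappa/2}R_t\big\}\;.
\]
For $\vartheta=\min\{\kappa/8,1/(2p)\}$, interpolation gives $\|v\|_E\lesssim Z^\vartheta R_t^{1-\vartheta}$. By continuity in the initial data, the same bound holds for $\diam(t)$. The Cauchy--Schwarz and Jensen inequalities yield the first claim with $\beta=p\vartheta$.

An invariant measure exists by Lemma~\ref{l:invariant}. Any two of them satisfy $|\nu(F)-\nu'(F)|\le\operatorname{Lip}(F)\,\EE\,\diam(t)$ for bounded Lipschitz $F$ and all $t\ge1$, which proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}, parts 1 and 3]
For $r>r_c$, apply Theorem~\ref{t:relax} with $\theta=0$ and $h=e^{-t/(2K)}$. Since $m_\ell(r,h)\le\chi_\ell(r)h$, we get $M(t)\lesssim e^{-t/(2K)}$, and Lemma~\ref{l:sync} applies.

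For $r<r_c$, choose $h_k\searrow0$ and $\ell_k\to\infty$ with $m_{\ell_k}(r,h_k)\to m_*(r)$. Let $\mu^+$ be a limit point as in Lemma~\ref{l:invariant}, and let $\mu^-$ be its image under $\phi\mapsto-\phi$. The means converge by Lemma~\ref{l:apriori}, and Theorem~\ref{t:sharp} bounds $m_*(r)$ from below.
\end{proof}

\begin{lem}\label{l:twopoint}
Suppose that the invariant measure $\mu$ at mass $r$ is unique. Then $\mu=\lim_\ell\mu_\ell$, with convergence of second moments, and $\mu$ is Euclidean invariant and reflection positive. Its two-point function has the form
\begin{equation}\label{e:KL}
S^r_\infty(x)=c_r+\int_{[0,\infty)}\frac{e^{-s|x|}}{4\pi|x|}\,\varrho_r(\md s)\;,
\end{equation}
where $c_r\ge0$ and $\varrho_r$ is a measure of mass at most $1$. If $r>r_c$, then
\[
0<S^r_\infty(x)\le\frac1{4\pi|x|}\;,\qquad\int S^r_\infty=\chi_\infty(r)\;,
\]
and the piecewise constant extensions of $S^r_{\eps,\ell}$ converge to $S^r_\infty$ in $L^2_{\rm loc}$ as $\eps\to0$ and then $\ell\to\infty$.
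\end{lem}

\begin{proof}
Convergence follows from Lemma~\ref{l:invariant}, and fourth moments are bounded by (C2) and Lemma~\ref{l:apriori}. Euclidean invariance follows from uniqueness, and reflection positivity is inherited from the lattice. The K\"all\'en--Lehmann representation \cite[Section~6.2]{GJ87} gives \eqref{e:KL} away from $x=0$.

By (C5), the Fourier transform of $S^r_\infty$ is a multiple of the Dirac mass at $0$ plus a function bounded by $|p|^{-2}$. This function lies in $L^1+L^2$, so $S_\infty^r$ is locally integrable and \eqref{e:KL} holds as an identity of distributions. Letting $|p|\to\infty$ in $\int(|p|^2+s^2)^{-1}\varrho_r(\md s)\le|p|^{-2}$ bounds the mass of $\varrho_r$.

Let $r>r_c$. By Theorem~\ref{t:gap}, $\int S^r_\infty=\chi_\infty(r)$, which is finite, and positive by \eqref{e:chi}. Hence $c_r=0$ and $\varrho_r\ne0$. Finally, $0\le\hat S^r_{\eps,\ell}(p)\le C(1+|p|^2)^{-1}$. By Parseval's identity, $\|S\|\le C$ and $\|S(\cdot+y)-S\|^2\le C|y|^{1/2}$ for $y\in\Lambda$. The Kolmogorov--Riesz criterion upgrades convergence as distributions to convergence in $L^2_{\rm loc}$.
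\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}, part 2]
Theorem~\ref{t:relax} gives
\[
\limsup_{t\to\infty}M(t)\le\limsup_{\ell\to\infty}m_\ell(r_c,h)+C\theta/h\;.
\]
Let $\theta\to0$ and then $h\to0$. Theorem~\ref{t:cont} shows that $M(t)\to0$, so Lemma~\ref{l:sync} gives uniqueness and synchronisation.

Suppose now that $\EE\,\diam(t)\le Ce^{-\gamma t}$ with $\gamma>0$. The stationary process is a limit of stationary lattice dynamics. Hence $P_s$ is self-adjoint on $L^2(\mu)$, and for $F=\phi(f)$ Fatou's lemma gives
\begin{equation}\label{e:energy}
\mu\big(F(F-P_sF)\big)=\tfrac12\EE\big|F(\Phi(s))-F(\Phi(0))\big|^2\le s\|f\|^2\;.
\end{equation}
For centred bounded Lipschitz $G$ we have $|P_s^nG|\le C_Ge^{-\gamma sn}$. By the spectral theorem and density, $P_s$ has norm at most $e^{-\gamma s}$ on centred functions. Letting $s\to0$ in \eqref{e:energy}, we find $(f,S^{r_c}_\infty*f)\le\|f\|^2/\gamma$. Spreading out $f\ge0$ gives $\int S_\infty^{r_c}\le1/\gamma$. But (C1), \eqref{e:chi} and Lemma~\ref{l:twopoint} imply
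\begin{equation}\label{e:nonint}
\int S^{r_c}_\infty\ge\sup_{r>r_c}\int S^r_\infty=\infty\;,
\end{equation}
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:os}]
In view of Lemma~\ref{l:twopoint}, \eqref{e:subg} and \eqref{e:nonint}, only the covariance bound remains. Choose $\bar f,\bar g\in C_c^\infty$ with $\bar f\ge|f|$ and $\bar g\ge|g|$. The functions $\|F'\|_\infty\phi(\bar f)\pm F(\phi(f))$ are increasing, and likewise for $G$. As in \cite{New80}, the FKG inequality therefore bounds the modulus of the covariance by a multiple of $(\bar f,S^r_\infty*\bar g(\cdot-L))$. For $r>r_c$ we conclude by Theorem~\ref{t:gap}.

For $r=r_c$ it suffices to show that the constant in \eqref{e:KL} vanishes. If $f\ge0$ and $\int f=1$, then (C1) and \eqref{e:diff} give
\[
c_{r_c}\le(f,S^{r_c}_\infty*f)\le\limsup_{\ell\to\infty}\Big(m_\ell(r_c,h)^2+\frac{m_\ell(r_c,h)}h\|f\|^2\Big)\;.
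\]
Let $\|f\|\to0$ and then $h\to0$, and use Theorem~\ref{t:cont}.
\end{proof}

\section{Entropy estimates in finite volume}\label{s:entropy}

We first prove a family of defective log-Sobolev inequalities on the lattice. Their consequences for the semigroup survive the limit $\eps\to0$ and yield Theorems~\ref{t:ultra} and~\ref{t:relax}.

\subsection{Defective log-Sobolev inequalities}

Fix $r,\eps,\ell$ and let $\mu=\mu^{r,0}_{\eps,\ell}$. Rescaling $\phi$ by $\sqrt T$ in \eqref{e:lattice} and expanding around the product Gaussian measure shows that, as operators on the fixed lattice,
\begin{equation}\label{e:largeT}
S^{r+T}=T^{-1}-T^{-2}(-\Delta_\eps+r+c_{\eps,\ell})+O(T^{-3})\;,\qquad T\to\infty\;.
\end{equation}
We may therefore define
\[
\omega_u=\lim_{T\to\infty}T^{-2}\exp\Big(2\int_u^T\chi(r+v)\,\md v\Big)\;,\qquad K_\theta=\int_\theta^\infty\omega_u\,\md u\;.
\]
By (C6), $\omega_u\le Cu^{-2}$ for $u\ge u_0$. Since $\chi$ is decreasing, we obtain
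\begin{equation}\label{e:K}
K_\theta\le C/\theta\quad(\theta\ge u_0)\;,\qquad\omega_\theta+K_\theta\le Ce^{C\chi(r+\theta)}\quad(\theta\ge0)\;.
\end{equation}

\begin{prop}\label{p:lsi}
Let $\theta\ge0$ and $h>0$ be such that $m=m(r,h)$ satisfies $4\theta m\le h$. Then every probability density $F$ with respect to $\mu$ satisfies
\[
\Ent_\mu F\le K_\theta\,I(F)+8\theta m^2\ell^3\;.
\]
\end{prop}

\begin{proof}
By approximation, we may assume that $F$ is smooth, strictly positive, and constant outside a compact set. Put $\nu=F\mu$ and $H=\Ent_\mu F$.

\smallskip\noindent\emph{(A) Decomposition of the entropy.}
Let $\phi$ have law $\nu$, let $B$ be an independent standard Brownian motion in $L^2(\Lambda)$, and set $y_u=u\phi+B_u$. For $\pi\in\{\mu,\nu\}$ define
\[
\pi_u(\md\psi)=(Z^\pi_u)^{-1}e^{(y_u,\psi)-u\|\psi\|^2/2}\,\pi(\md\psi)\;,
\]
and let $a^\pi_u$ and $\Sigma^\pi_u$ be the mean and covariance of this probability measure. It\^o's formula gives
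\[
\md\log Z^\pi_u=(a_u^\pi,\md y_u)-\tfrac12\|a_u^\pi\|^2\,\md u\;,\qquad\md a^\pi_u=\Sigma^\pi_u(\md y_u-a_u^\pi\,\md u)\;.
\]
Since $\nu_u$ is the conditional law of $\phi$ given $(y_s)_{s\le u}$, the innovation $\md\tilde B_u=\md y_u-a^\nu_u\,\md u$ is a Brownian motion. With $b_u=a_u^\nu-a_u^\mu$, we find
\begin{equation}\label{e:ito}
\begin{split}
\md\log\mu_u(F)&=(b_u,\md\tilde B_u)+\tfrac12\|b_u\|^2\,\md u\;,\\
\md b_u&=-\Sigma^\mu_ub_u\,\md u+(\Sigma_u^\nu-\Sigma_u^\mu)\,\md\tilde B_u\;.
\end{split}
\end{equation}
The measure $\mu_u$ is \eqref{e:lattice} with mass $r+u$ and field $y_u$. By (C3) and the Schur test, $\Sigma^\mu_u\le\chi(r+u)$ as an operator. As $F$ is bounded above and below, $\Sigma_u^\nu$ and $b_u$ are bounded too, so the stochastic integrals in \eqref{e:ito} are martingales.

For $G\in L^2(\mu)$, both $\nu_T(G)$ and $\mu_T(G)$ converge to $G(\phi)$ in $L^2$ as $T\to\infty$. For $\nu_T$ this is martingale convergence, since $y_T/T\to\phi$. For $\mu_T$ the same argument applies when $\phi$ has law $\mu$, and our probability measure has the bounded density $F(\phi)$ with respect to that one. Setting $J_u=\EE\|b_u\|^2$, we conclude from \eqref{e:ito} that
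\begin{equation}\label{e:decomp}
H=\frac12\int_0^\infty J_u\,\md u\;,\qquad\EE H(\nu_u|\mu_u)=H-\EE\log\mu_u(F)\le H\;,
\end{equation}
where $H(\cdot|\cdot)$ denotes relative entropy.

\smallskip\noindent\emph{(B) Small scales.}
By \eqref{e:ito}, $J_u'\ge-2\chi(r+u)J_u$. Write $\mu\propto e^{-U}$. Integration by parts under $\mu_T$ and $\nu_T$ gives
\[
Tb_T=\nu_T(\nabla\log F)+\mu_T(\nabla U)-\nu_T(\nabla U)\;,
\]
which converges in $L^2$ to $\nabla\log F(\phi)$. Thus $T^2J_T\to I(F)$, and Gronwall's lemma yields
\begin{equation}\label{e:small}
J_u\le\omega_uI(F)\;.
\end{equation}

\smallskip\noindent\emph{(C) Large scales.}
Let $a_s(g)$ be the mean of $\phi$ at mass $s$ and field $g$, and let $\Sigma$ be the covariance at mass $r$ and constant field $h$. Let $y,f\in\R^\Lambda$. By FKG, both $a_{r+u}(y)$ and $a_{r+u}(y+f)$ lie between $a_{r+u}(g-k)$ and $a_{r+u}(g+k)$, where $g=y+f/2$ and $k=|f|/2$. Applying (C3), (C1) and GHS in turn, we obtain the pointwise bound
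\[
|a_{r+u}(y+f)-a_{r+u}(y)|\le2a_{r+u}(k)\le2a_r(h+k)\le2m+\Sigma|f|\;.
\]
The kernel of $\Sigma$ is non-negative with integral $\partial_hm\le m/h$, so $\Sigma\le m/h$ as an operator. Replacing $f$ by $sf$, pairing with $f$ and integrating over $s\in[0,1]$ gives
\[
\log\mu_u\big(e^{(f,\,\cdot\,-a^\mu_u)}\big)\le2m\ell^{3/2}\|f\|+\frac m{2h}\|f\|^2\;.
\]
By the entropy inequality, $(f,b_u)$ is at most $H(\nu_u|\mu_u)$ plus the right-hand side. Optimising over positive multiples $f$ of $b_u$, we get
\[
\|b_u\|\le2m\ell^{3/2}+\sqrt{2mH(\nu_u|\mu_u)/h}\;.
\]
With \eqref{e:decomp}, this shows that $J_u\le8m^2\ell^3+4mH/h$.

We use this bound for $u\le\theta$ and \eqref{e:small} for $u>\theta$ to find
\[
H\le4\theta m^2\ell^3+\frac{2\theta m}hH+\frac12K_\theta I(F)\;.
\]
Since $2\theta m/h\le1/2$, the claim follows.
\end{proof}

\subsection{Proof of Theorems~\ref{t:ultra} and~\ref{t:relax}}

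Gross's theorem \cite[Section~5.2]{BGL14} states that an inequality $\Ent F\le KI(F)+d$ for all densities $F$ implies the bound
\begin{equation}\label{e:hyper}
\|P_t\|_{L^p\to L^q}\le e^{d(1/p-1/q)}\qquad\text{for }1<p\le q\le1+(p-1)e^{t/K}
\end{equation}
on the associated Langevin semigroup.

By Lemma~\ref{l:apriori} there is $A\ge1$ such that $m_{\eps,\ell}(r,h)\le Ah^{3/4}$ for each $h\ge1$ and small $\eps$. Given $\theta\ge0$, we may thus apply Proposition~\ref{p:lsi} with $h=(4A(1+\theta))^4$. This gives \eqref{e:hyper} on the lattice, with
\[
d=d_\theta=C\theta(1+\theta)^6\ell^3
\]
and with any $K$ that bounds $K_\theta$ for small $\eps$. By duality, \eqref{e:hyper} is a bound on $\EE\,G(\Phi(0))F(\Phi(t))$ for the stationary process and bounded continuous cylindrical $F,G$. By Theorem~\ref{t:torus}, it therefore also holds for $P_t^\ell$ and $\mu_\ell$. For the same reason, $P_t^\ell$ is symmetric with respect to $\mu_\ell$.

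\begin{proof}[Proof of Theorem~\ref{t:ultra}]
For $k\ge0$, let $p_k=1+2^k$ and $\theta_k=\theta_0(k+1)^2$, where $\theta_0\ge u_0$. By \eqref{e:K} and \eqref{e:hyper}, there are times $t_k\le C/\theta_k$ such that
\[
\log\|P^\ell_{t_k}\|_{L^{p_k}\to L^{p_{k+1}}}\le C2^{-k}\theta_k^7\ell^3\;.
\]
Choose $\theta_0$ so large that $\sum_kt_k\le1/2$. Composing these bounds, as in \cite{DS84}, gives $\|P^\ell_{1/2}\|_{L^2\to L^\infty}\le e^{C\ell^3}$. By symmetry, $\|P^\ell_1\|_{L^1\to L^\infty}\le e^{2C\ell^3}$.

For bounded continuous $F\ge0$ we thus have $P_1^\ell F\le e^{2C\ell^3}\mu_\ell(F)$ almost everywhere. The Feller property and the full support of $\mu_\ell$ extend this to every initial condition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:relax}]
Since $r+\theta>r_c$, we have $\sup_\ell\chi_\ell(r+\theta)<\infty$. By \eqref{e:K}, the bound \eqref{e:hyper} holds with $K$ independent of $\ell$ and $d\le C\theta\ell^3$. The law of $\Phi_\ell(\phi;t)$ has density $\rho_t=P^\ell_{t-1}\rho_1$, and Theorem~\ref{t:ultra} gives $\log\|\rho_1\|_{L^p}\le C(p-1)\ell^3$. Taking $q=2$ and $p=1+e^{-(t-1)/K}$, we get
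\[
\log\|\rho_t\|_{L^2}\le C\ell^3\big(\theta+e^{-(t-1)/K}\big)\;.
\]
By the Jensen and Cauchy--Schwarz inequalities,
\[
\frac h2\,\EE(\Phi_\ell(\phi;t),1)\le\log\mu_\ell\big(\rho_t\,e^{h(\cdot,1)/2}\big)\le\log\|\rho_t\|_{L^2}+\frac12\log\mu_\ell\big(e^{h(\cdot,1)}\big)\;.
\]
The last logarithm equals $\ell^3\int_0^hm_\ell(r,s)\,\md s\le\ell^3h\,m_\ell(r,h)$. Dividing by $h\ell^3/2$ completes the proof.
\end{proof}

\section{The phase transition}\label{s:transition}

In this section we prove Theorems~\ref{t:gap}--\ref{t:cont}. Quantities without an index $\ell$ or $\infty$ refer to the lattice.

\subsection{Proof of Theorem~\ref{t:gap}}

For $\gamma\in(0,1]$, let $\psi(x)=\cosh(\gamma x_1)-1$, with $x_1$ represented in $[-\ell/2,\ell/2]$. Reducing a coordinate modulo $\ell$ can only decrease its modulus, so the addition formula for $\cosh$ gives
\[
\tfrac12\big(\psi(x+y)+\psi(x-y)\big)\le\psi(x)+\psi(y)+\psi(x)\psi(y)\;.
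\]
Set $Y_u=\int\psi S^{r+u}>0$. Since $S$ is even, the last bound in \eqref{e:diff} implies $-Y_u'\le2\chi(r+u)Y_u+Y_u^2$. As $\omega_u'=-2\chi(r+u)\omega_u$, this reads
\[
(\omega_u/Y_u)'\le\omega_u\;.
\]
By \eqref{e:largeT}, as $T\to\infty$ we have $T^2\omega_T\to1$ and $T^2Y_T\to\Delta_\eps\psi(0)\in(0,2\gamma^2]$. Integrating over $u\ge0$ gives
\[
\omega_0/Y_0\ge(2\gamma^2)^{-1}-K_0\;.
\]
For $r>r_c$ and small $\eps$, both $\omega_0$ and $K_0$ are bounded by \eqref{e:K}. Hence $Y_0\le C$ for a sufficiently small $\gamma$ independent of $\eps$ and $\ell$. The same holds for the other two coordinates, which proves the theorem.\qed

\subsection{Proof of Theorem~\ref{t:sharp}}\label{s:sharp}

We recall the approximation of Simon and Griffiths \cite{SG73}. Attach a block of $N$ Ising spins $\sigma_{x,i}$ to each $x\in\Lambda$ and set
\[
\phi_x=\alpha N^{-3/4}\sum_{i=1}^N\sigma_{x,i}\;,\qquad\alpha^{-4}=3\lambda\eps^3\;.
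\]
Under the weight $\exp(\sqrt N\phi_x^2/(2\alpha^2))$, the law of $\phi_x$ converges as $N\to\infty$ to the law with density proportional to $\exp(-\lambda\eps^3\phi^4/4)$, and $e^{c\phi_x^2}$ is uniformly integrable for every $c$. Let $Q$ be the quadratic and linear part of the action in \eqref{e:lattice}. For large $N$, the weight $e^{\mathcal H}$ with
\begin{equation}\label{e:SG}
\mathcal H=\frac{\sqrt N}{2\alpha^2}\sum_{x\in\Lambda}\phi_x^2-Q(\phi)
\end{equation}
defines an Ising ferromagnet, and the moments of $\phi$ converge to those of \eqref{e:lattice}.

\begin{lem}\label{l:abf}
For all $\eps,\ell,r$ and $h>0$, one has $m\le h\,\partial_hm-3\lambda m^2\,\partial_rm$.
\end{lem}

\begin{proof}
Consider a translation invariant Ising ferromagnet on a discrete torus, with weight $e^{\beta\mathcal H}$, where $\mathcal H$ includes a constant positive field proportional to $h$. The inequality of \cite{ABF87} states that its magnetisation $\mathsf M$ satisfies
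\[
\mathsf M\le h\,\partial_h\mathsf M+\mathsf M^3+\beta\mathsf M^2\partial_\beta\mathsf M\;.
\]
It applies to \eqref{e:SG} when $N=(\ell/\eps)^k$, since the spins can then be indexed by a torus of dimension $3+k$. Let $m_N=\av{\phi_0}=\alpha N^{1/4}\mathsf M$. At $\beta=1$,
\[
\partial_\beta m_N=\av{\phi_0;\mathcal H}=-\frac{\sqrt N}{\alpha^2\eps^3}\,\partial_rm_N+O(1)\qquad\text{as }N\to\infty\;.
\]
Multiplying the inequality by $\alpha N^{1/4}$, we obtain
\[
m_N\le h\,\partial_hm_N-\frac{m_N^2}{\alpha^4\eps^3}\,\partial_rm_N+O(N^{-1/2})\;.
\]
It remains to let $N\to\infty$.
\end{proof}

The map $m(r,\cdot)$ is an increasing diffeomorphism of $\R$ fixing $0$. For $a>0$, define $g(r,a)$ by $m(r,a\,g(r,a))=a$. It extends continuously to $a=0$ by $g(r,0)=1/\chi(r)$. By implicit differentiation, Lemma~\ref{l:abf} is equivalent to $\partial_ag\le3\lambda a\,\partial_rg$. Hence $a\mapsto g(r_c-\frac32\lambda a^2,a)$ is non-increasing, so that
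\[
m\big(r_c-\tfrac32\lambda a^2,\,h\big)\ge a\qquad\text{whenever }h\ge a/\chi(r_c)\;.
\]
Fix $a,h>0$. By \eqref{e:chi}, this condition on $h$ holds for infinitely many $\ell$ and small $\eps$. Therefore $m_*(r_c-\frac32\lambda a^2)\ge a$, which is Theorem~\ref{t:sharp}.\qed

\subsection{Comparison of two-point functions}

Fix $r$ and $h>0$, and set
\[
G(x)=\av{\phi_0\phi_x}_{r,h}\;,\qquad D=G-S\;.
\]
By (C1) and (C3),
\begin{equation}\label{e:D}
(m^2-S)_+\le D\le m^2\;.
\end{equation}
Our aim is to control $D$ by $D(0)$, uniformly in $\eps$. For $W\in\R^\Lambda_{\ge0}$, let $m_W(x)$ be the mean of $\phi_x$ at mass $r+W$ and field $h$. Let $S_W(x,y)$ be the two-point function at mass $r+W$ and field $0$. We first express two correlation functions in terms of random masses.

\begin{lem}\label{l:random}
\emph{(a)} There is a random $V\in\R^\Lambda_{\ge0}$ such that, for all $x,u\in\Lambda$,
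\[
D(x)=m\,\EE m_V(x)\;,\qquad m\,\EE\big(V(u)m_V(x)\big)\le3\lambda S(u)D(x-u)\;.
\]
\emph{(b)} For $W\in\R^\Lambda_{\ge0}$ and $y\in\Lambda$, there is a random $V'\in\R^\Lambda_{\ge0}$ such that, for all $u\in\Lambda$,
\[
\tfrac12\av{\phi_0;\phi_y^2}_{r+W,h}=m_W(y)\,\EE S_{W+V'}(0,y)\;,\qquad m_W(y)\,\EE V'(u)\le3\lambda G(u-y)m_W(u)\;.
\]
\end{lem}

\begin{proof}
We use the random current representation of the Ising model \eqref{e:SG}, with the field represented by edges to a ghost vertex. Source sets $\partial\mathbf n$ list only ordinary spins and are understood modulo $2$. The weight of a set of pairs of currents is normalised by the two partition functions.

The switching lemma \cite[Lemma~2.2]{ADS15} applies when $\mathbf n_2$ lives on a subgraph of the graph of $\mathbf n_1$. It moves a pair of sources from $\mathbf n_2$ to $\mathbf n_1$, at the price of the indicator that they are connected by $\mathbf n_1+\mathbf n_2$ within that subgraph. We write $\av{\cdot}^0$ for expectation in zero field. A subscript $\setminus\mathcal K$ means that the spins in $\mathcal K$ are deleted, that is, replaced by $0$.

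\smallskip\noindent\emph{(A) Identities for (a).}
Let $\mathbf n_1$ be a current with the ghost and $\mathbf n_2$ a current without it. Let $\PP_i$ be their law when $\partial\mathbf n_1=\{i\}$ and $\partial\mathbf n_2=\emptyset$. Let $\mathcal K$ be the cluster of $i$ in $\mathbf n_1+\mathbf n_2$, where connections through the ghost are not allowed. By switching,
\begin{equation}\label{e:sw1}
\av{\sigma_i}\,\PP_i(k\in\mathcal K)=\av{\sigma_i\sigma_k}^0\av{\sigma_k}\;.
\end{equation}
Also by switching, $d(i,j)=\av{\sigma_i\sigma_j}-\av{\sigma_i\sigma_j}^0$ is the weight of the pairs with $\partial\mathbf n_1=\{i,j\}$ and $\partial\mathbf n_2=\emptyset$ in which $i$ and $j$ lie in different clusters. Summing over the cluster of $i$ gives
\begin{equation}\label{e:sw2}
d(i,j)=\av{\sigma_i}\,\EE_i\av{\sigma_j}_{\setminus\mathcal K}\;.
\end{equation}
Now impose in addition that $k$ lies in the cluster of $i$, and sum over the cluster of $j$ instead. Using \eqref{e:sw1} in the complement of that cluster, and then Griffiths' inequality and \eqref{e:sw2}, we get
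\begin{equation}\label{e:sw3}
\av{\sigma_i}\,\EE_i\big(\one_{k\in\mathcal K}\av{\sigma_j}_{\setminus\mathcal K}\big)=\av{\sigma_j}\,\EE_j\big(\av{\sigma_i\sigma_k}^0_{\setminus\mathcal K}\av{\sigma_k}_{\setminus\mathcal K}\big)\le\av{\sigma_i\sigma_k}^0\,d(j,k)\;.
\end{equation}

\smallskip\noindent\emph{(B) Identities for (b).}
We work at mass $r+W$ and let both currents use the ghost. Let $\PP_i'$ be their law when $\partial\mathbf n_1=\{i\}$ and $\partial\mathbf n_2=\emptyset$, and let $\mathcal K$ now be the set of spins connected to the ghost. By switching,
\begin{equation}\label{e:sw4}
\av{\sigma_i}\,\PP'_i(k\in\mathcal K)=\av{\sigma_i\sigma_k}\av{\sigma_k}\;.
\end{equation}
Moreover, $\av{\sigma_l;\sigma_i\sigma_j}$ is the weight of the pairs with $\partial\mathbf n_1=\{l,i,j\}$, $\partial\mathbf n_2=\emptyset$ and $l\notin\mathcal K$. By parity, exactly one of $i,j$ then lies in $\mathcal K$. Summing over $\mathcal K$ gives
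\begin{equation}\label{e:sw5}
\av{\sigma_l;\sigma_i\sigma_j}=\av{\sigma_i}\,\EE_i'\av{\sigma_l\sigma_j}^0_{\setminus\mathcal K}+\av{\sigma_j}\,\EE_j'\av{\sigma_l\sigma_i}^0_{\setminus\mathcal K}\;.
\end{equation}

\smallskip\noindent\emph{(C) The limit $N\to\infty$.}
Take $i$ in the block of $0$ in case (a), and in the block of $y$ in case (b). Let $n_u$ be the number of spins of $\mathcal K$ in the block of $u$, and set
\[
V_N(u)=\frac{n_u}{\alpha^2\eps^3\sqrt N}\;.
\]
By permutation symmetry within blocks, the law of $V_N$ does not depend on the choice of $i$. The same symmetry shows that, if $k$ is in the block of $u$, then the sum of $\av{\sigma_i\sigma_k}$ over $i$ in the block of $x$ equals $\alpha^{-2}\sqrt N\av{\phi_x\phi_u}$.

Recall that $\alpha^{-4}\eps^{-3}=3\lambda$, and sum the identities above over blocks. From \eqref{e:sw1} and \eqref{e:sw4} we get, respectively,
\[
\EE V_N(u)=3\lambda\av{\phi_0\phi_u}^0\;,\qquad\av{\phi_y}\,\EE V_N(u)=3\lambda\av{\phi_y\phi_u}\av{\phi_u}\;.
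\]
In both cases $V_N$ is therefore tight. From \eqref{e:sw2}, \eqref{e:sw3} and \eqref{e:sw5} we get the other three relations of the lemma at finite $N$, with deletion of $\mathcal K$ in place of the additional random mass.

It remains to identify the effect of deletion. If $n$ spins are deleted from a block and $s$ is the sum of the remaining ones, the first term in \eqref{e:SG} for that block is
\[
\frac{s^2}{2N}=\frac{s^2}{2(N-n)}-\frac N{N-n}\,\frac n{\alpha^2\sqrt N}\,\frac{\phi^2}2\;.
\]
The first term on the right is the Simon--Griffiths weight for $N-n$ spins. Hence, if $V_N\to V$, the correlations of the depleted system converge to those of \eqref{e:lattice} with additional mass $V$. They are also bounded by the correlations without deletion. We pass to a subsequence along which $V_N$ converges in law and use Skorokhod's representation. The equalities then follow by dominated convergence, and the inequalities by Fatou's lemma. In (b) we also use $\av{\phi_y\phi_u}_{r+W,h}\le G(u-y)$.
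\end{proof}

\begin{prop}\label{p:compare}
Let $r_1\ge r$, $S_1=S^{r_1}$ and $\chi_1=\int S_1$. Suppose that
\begin{equation}\label{e:bubble}
12\lambda\int S_1\,(S+m^2)\le1\;.
\end{equation}
Then, for all $\delta,R>0$,
\[
\frac12\int S_1D\le\frac{D(0)}\delta+\delta m^2\chi_1\Big(\chi_1+\int_{|x|\le2R}S\Big)+m^2\int_{|x|>R}S_1\;.
\]
\end{prop}

\begin{proof}
For any $U\ge0$, (C1) and the Lebowitz inequality give
\[
S_U(0,y)\ge S_{r_1-r+U}(0,y)\ge S_1(y)-\int S_1(u)U(u)S_1(u-y)\,\md u\;.
\]
Inserting this into Lemma~\ref{l:random}(b), we obtain
\begin{multline}\label{e:lower}
\tfrac12\av{\phi_0;\phi_y^2}_{r+W,h}\ge S_1(y)m_W(y)\\
-\int S_1(u)S_1(u-y)\big(W(u)m_W(y)+3\lambda G(u-y)m_W(u)\big)\,\md u\;.
\end{multline}
Let $B=\{|x|\le R\}$ and $\chi_R=\int_{|x|\le2R}S$. Take $W=V+s\one_B$, with $V$ from Lemma~\ref{l:random}(a) and $s\in[0,\delta]$. By (C1)--(C3),
\[
m_W\le m_V\le m\;,\qquad m_W(y)\ge m_V(y)-\delta m\chi_R\quad\text{for }y\in B\;.
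\]
The integral over $y\in B$ of the left-hand side of \eqref{e:lower} equals $-\partial_sm_W(0)$. Its average over $s\in[0,\delta]$ is thus at most $m_V(0)/\delta$, and so
\begin{multline*}
\frac{m_V(0)}\delta\ge\int_BS_1m_V-\delta m\chi_1(\chi_R+\chi_1)\\
-\iint S_1(u)S_1(u-y)\big(V(u)m_V(y)+3\lambda G(u-y)m_V(u)\big)\,\md u\,\md y\;.
\end{multline*}
Multiply by $m$ and take expectations. Lemma~\ref{l:random}(a) yields
\[
\frac{D(0)}\delta\ge\int_BS_1D-\delta m^2\chi_1(\chi_R+\chi_1)-3\lambda\Big(\int S_1(S+G)\Big)\Big(\int S_1D\Big)\;.
\]
By \eqref{e:D} and \eqref{e:bubble}, $3\lambda\int S_1(S+G)\le1/2$. Since $D\le m^2$ outside $B$, the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{t:cont}}

Write $m_*=m_*(r_c)$ and $z_0=1+\sup_\ell m_\ell(r_c,1)$, which is finite by Lemma~\ref{l:apriori}. For small $\eps$ we have $m(r,h)\le z_0$ for all $r\ge r_c$ and $h\in[0,1]$. Below, $\tau$ ranges over $\{1/j:j\in\N_+\}$.

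\smallskip\noindent\emph{(A) The magnetisation along rays.}
Choose $\ell_k\to\infty$ with $m_{\ell_k}(r_c,1/k)\ge m_*-1/k$. Holomorphic functions on the right half-plane which have non-negative real part and are bounded at one point form a normal family. By (C4), we may therefore pass to a subsequence along which $m_{\ell_k}(r,\cdot)$ converges to such a function $\bar m(r,\cdot)$, for $r=r_c$ and for every $r=r_c+\tau$. By the choice of $\ell_k$ and monotonicity in $h$, we have $\bar m(r_c,h)\searrow m_*$ as $h\searrow0$. We claim that
\begin{equation}\label{e:ray}
f_\tau(z):=\bar m(r_c+\tau,z\tau)\longrightarrow m_*\qquad\text{as }\tau\to0\;,\quad\text{for every }z>0\;.
\end{equation}
First let $z\ge z_0$ and $h_0>0$, with $h_0+z\tau\le1$. By \eqref{e:diff}, for $s\in[0,\tau]$,
\[
\frac{\md}{\md s}m(r_c+s,h_0+zs)\ge(z-m)\,\partial_hm\ge0\;.
\]
Passing to the limit and letting $h_0\to0$ gives $f_\tau(z)\ge m_*$. On the other hand, $f_\tau(z)\le\bar m(r_c,z\tau)\to m_*$. This proves \eqref{e:ray} for $z\ge z_0$. The functions $f_\tau$ again form a normal family on the right half-plane, so Vitali's theorem gives \eqref{e:ray} for all $z>0$.

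\smallskip\noindent\emph{(B) Choice of the mass.}
Fix $z>0$ and $\tau$ with $h=z\tau\le1$, and set $r'=r_c+\tau/2$. Translation invariance gives $\partial_h\av{\phi_0^2}=-2\partial_rm$. Making the dependence of $D$ on $r$ explicit, we find
\[
\int_{r'}^{r_c+\tau}D^r(0)\,\md r=2\int_0^h\big(m(r',s)-m(r_c+\tau,s)\big)\,\md s\le2z_0z\tau\;.
\]
Hence there is $r\in[r',r_c+\tau]$, depending on $\eps$ and $\ell$, with $D^r(0)\le4z_0z$. For this $r$, (C1) and \eqref{e:D} give
\begin{equation}\label{e:choice}
S^r\le S^{r'}\;,\qquad D^r\ge\big(m(r_c+\tau,h)^2-S^{r'}\big)_+\;.
\end{equation}

\smallskip\noindent\emph{(C) Conclusion.}
Let $r_1\ge r_c+1$. By Parseval's identity and (C5),
\[
\int S^{r_1}S^{r'}\le\ell^{-3}\chi(r_1)\chi(r')+C\ell^{-3}\sum_{p\in(2\pi\Z/\ell)^3\setminus\{0\}}\frac{\min\{\chi(r_1),|p|^{-2}\}}{|p|^2}\;.
\]
Since $r'>r_c$, the upper limit of the right-hand side as $\eps\to0$ and $\ell\to\infty$ is at most $C\chi_\infty(r_1)^{1/2}$, with $C$ universal. By (C6) and monotonicity, $\chi_\infty(r_1)\to0$ as $r_1\to\infty$. We can therefore fix $r_1$, independently of $z$ and $\tau$, such that \eqref{e:bubble} holds for large $\ell$ and small $\eps$.

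Apply Proposition~\ref{p:compare} at the mass $r$ chosen in (B), and use \eqref{e:choice} to eliminate $r$. Let $\eps\to0$ and then $\ell=\ell_k\to\infty$. By Lemma~\ref{l:twopoint} at the masses $r'$ and $r_1$, and Theorem~\ref{t:gap} at the mass $r_1$, we obtain
\[
\int_{\R^3}S^{r_1}_\infty(x)\Big(f_\tau(z)^2-\frac1{4\pi|x|}\Big)_+\md x\le C\Big(\frac z\delta+\delta(1+R^2)+e^{-cR}\Big)\;,
\]
with $C$ and $c$ independent of $\tau,z,\delta,R$. Let $\tau\to0$ using \eqref{e:ray}, and then let $z\to0$, $\delta\to0$ and $R\to\infty$, in this order. This gives
\[
\int_{\R^3}S_\infty^{r_1}(x)\Big(m_*^2-\frac1{4\pi|x|}\Big)_+\md x=0\;.
\]
Since $S^{r_1}_\infty$ is strictly positive, $m_*=0$.\qed

\appendix
\section{A priori bound in an external field}\label{s:apriori}

\begin{proof}[Proof of Lemma~\ref{l:apriori}]
Let $H_n(\phi)=hn\tanh((\phi,1)/n)$. This is a bounded cylindrical functional whose $L^2$ gradient is bounded pointwise by $h$. By \cite[Theorem~2.2]{DHYZ25}, the equation on $\T^3_\ell$ with additional drift $\nabla H_n(\Phi)$ has invariant measure $\nu_n\propto e^{H_n}\mu_\ell$.

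Consider this equation with mollified noise, and let $X$ be the convolution of the noise with the truncated heat kernel. We apply the bound of \cite{MW20} to $\Phi-X$, in the version with a source term given in \cite[Theorem~A.2]{DHYZ25}. This is done as in \cite[Lemma~4.36]{DHYZ25}, with our additional drift included in the source called $h_3$ there. For every initial condition, it gives
\[
|(\Phi-X)(1,x)|\le C\big(1+Y_x+h^{1/3}\big)^{2/(1-2\kappa)}\;.
\]
Here $Y_x$ is the local size, on $[0,1]\times B(x,2)$, of the renormalised model and of the smooth forcing created by the truncation of the kernel. It depends only on the noise.

By \cite[Appendix~B]{DHYZ25}, the moments of $\|X(1)\|_{E'}$ and of $\sup_x\av{x}^{-a}Y_x$, for any $a>0$, remain bounded uniformly in $\ell$ as the mollification is removed. Since $2/(3-6\kappa)\le3/4$, we get $\EE\|\Phi(1)\|_{E'}^2\le C(1+h)^{3/2}$. By invariance, $\nu_n(\|\phi\|_{E'}^2)$ obeys the same bound.

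As $n\to\infty$, the densities of $\nu_n$ converge pointwise to that of $\mu_\ell^{r,h}$, because $e^{H_n}\le e^{h|(\phi,1)|}$ is dominated by an integrable function. Fatou's lemma gives the first bound of the lemma. The second follows since $m_\ell(r,h)=\mu_\ell^{r,h}(\phi(f))$ for any fixed $f\in C_c^\infty(\R^3)$ with $\int f=1$.
\end{proof}

\end{document}
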